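\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\K{\mathbb{K}}
\def\SH{{\rm SH}}
\def\HF{{\rm HF}}
\def\CF{{\rm CF}}
\def\Ham{{\rm Ham}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Int}{\operatorname{Int}}

\begin{document}

\title[Persistence modules, capacities and coefficients]{Persistence modules, symplectic capacities and fields of coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare star-shaped domains in $\R^{2n}$ by reading the barcode of filtered symplectic homology over several fields at once. The length of the bar of the unit is a symplectic capacity. We prove that for $n\geq 6$ the capacities belonging to different primes are independent: finitely many of them take any prescribed positive values on a suitable smooth star-shaped domain. In these dimensions we also show that the coarse symplectic Banach-Mazur distance has quasi-flats of every dimension, a result previously known in $\R^4$. Finally, we deduce that displacement energy is not bounded by any multiple of the symplectic homology capacity over $\F_p$, and that the spectral norms over different finite prime fields define different topologies, none of which is Hofer's.
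\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Barcodes have become a standard way of extracting numbers from Floer theory. They were applied to Hofer's geometry in \cite{PS,UZ}, and a general account is given in \cite{PRSZ}. Stojisavljevi\'c and Zhang \cite{SZ} and Usher \cite{Ush} used the barcode of filtered symplectic homology to measure distances between Liouville domains. The idea which we take from \cite{SZ} is to equip a domain with several thin parts, each responsible for a long bar. The parts can be resized independently, and a stability theorem turns the motion of the bars into a lower bound on distance.

That stability theorem applies to embeddings whose compositions are unknotted. Here we look for obstructions to \emph{all} embeddings. One bar, that of the unit, obstructs all of them. We obtain many bars from this one by changing the field of coefficients, and we build thin parts each of which is seen by just one of the chosen fields.

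\subsection{The quantitative set-up}

A \emph{star-shaped domain} is a compact domain in $\R^{2n}$ whose boundary is smooth and outward transverse to the radial vector field. Let $\mathcal S_{2n}$ be the set of these domains. For $C>0$, we write $CU$ for the dilate of $U$ in which symplectic areas are multiplied by $C$. The notation $U\hookrightarrow V$ means that $U$ embeds symplectically into $V$.

\begin{dfn}[Ostrover, Polterovich; see \cite{Ush}]
The \emph{coarse symplectic Banach-Mazur distance} between $U,V\in\mathcal S_{2n}$ is
\[ d_c(U,V)=\inf\{\ln C \mid C\geq1,\ C^{-1}U\hookrightarrow V,\ C^{-1}V\hookrightarrow U\}. \]
\end{dfn}

Let $\K$ be a field. The filtered symplectic homology groups $\SH^\beta(U;\K)$, $\beta>0$, form a persistence module. For small $\beta$ it is one-dimensional and spanned by the unit.

\begin{dfn}[\cite{FHW,Vit99}]\label{def-cap}
The \emph{symplectic homology capacity} $c_\K(U)$ is the infimum of the levels $\beta$ at which the unit vanishes in $\SH^\beta(U;\K)$. For a prime $p$ we abbreviate $c_p=c_{\F_p}$.
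\end{dfn}

The following stability property is well known. It is a by-product of Section \ref{sec-SH}.

\begin{theorem}\label{stability}
For every field $\K$ and all $U,V\in\mathcal S_{2n}$,
\[ |\ln c_\K(U)-\ln c_\K(V)|\leq d_c(U,V). \]
\end{theorem}

\subsection{Large-scale geometry of the space of star-shaped domains}

We consider two questions.
\begin{itemize}
\item[\textbf{(A)}] Are the capacities $c_\K$ equal, or at least comparable, on $\mathcal S_{2n}$? Are they comparable to displacement energy?
\item[\textbf{(B)}] For $n>2$, does $(\mathcal S_{2n},d_c)$ contain a quasi-isometric copy of $\R^N$ for every $N$?
\end{itemize}

Concerning \textbf{(A)}, on a convex domain $c_\K$ is the least action of a closed characteristic \cite{AK,Irie}, whatever the field. Hermann \cite{Her98} showed that Gromov width and displacement energy are not comparable on $\mathcal S_{2n}$, using thin domains built around a Lagrangian torus. Dependence on coefficients is known for other invariants. Kawamoto and Shelukhin \cite{KS} found it for spectral invariants of $\C P^n$, where it comes from holomorphic spheres. \c Cineli, Ginzburg and G\"urel \cite{CGG} showed that the sequence of equivariant spectral invariants behaves differently in positive and in zero characteristic. We know of no earlier star-shaped domain on which $c_\K$ depends on $\K$.

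Concerning \textbf{(B)}, Usher \cite{Ush} constructed quasi-flats of every dimension for the \emph{fine} distance, which includes an unknottedness condition. He also showed that the fine distance can be large when $d_c$ is small. Cristofaro-Gardiner and Hind \cite{CGH} obtained quasi-flats of every dimension for $d_c$ on $\mathcal S_4$. Their tool is embedded contact homology, which is confined to dimension four.

Our main result is the following.

\begin{theorem}\label{main}
Let $n\geq6$ and let $p_1,\dots,p_N$ be distinct primes. For any positive numbers $a_1,\dots,a_N$ there is a domain $U\in\mathcal S_{2n}$ such that
\[ c_{p_j}(U)=a_j,\qquad j=1,\dots,N. \]
\end{theorem}

The same construction answers \textbf{(B)} in these dimensions, with multiplicative constant one.

\begin{theorem}\label{flats}
Let $n\geq6$. For every $N\geq1$ and $\varepsilon>0$ there is a map $\Psi:\R^N\to\mathcal S_{2n}$ such that, for all $\vec x,\vec y\in\R^N$,
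\[ |\vec x-\vec y|_\infty-\varepsilon\leq d_c(\Psi(\vec x),\Psi(\vec y))\leq|\vec x-\vec y|_\infty . \]
\end{theorem}

Both theorems reduce to the next proposition.

\begin{prop}\label{family}
Let $n\geq6$, let $p_1,\dots,p_N$ be distinct primes and let $\eta>0$. There are domains $U_{\vec a}\in\mathcal S_{2n}$, $\vec a\in(0,\infty)^N$, with the following properties.
\begin{itemize}
\item[(1)] If $a_j\leq Cb_j$ for all $j$, then $C^{-1}U_{\vec a}\hookrightarrow U_{\vec b}$.
\item[(2)] $a_j\leq c_{p_j}(U_{\vec a})\leq(1+\eta)a_j$ for all $j$.
\end{itemize}
\end{prop}

The domains are first constructed in a product $\widehat W\times\C^{n-5}$. Here $W$ is a contractible Weinstein domain containing disjoint subdomains $W_1,\dots,W_N$, and $\SH(W_j;\F_{p_i})$ is non-zero exactly when $i=j$. Over each $W_j$ we place a ball of capacity $a_j$. The field $\F_{p_j}$ detects the ball over $W_j$ and almost ignores the others. Although $\widehat W$ is exotic, its product with $\C^{n-5}$ is the standard $\R^{2n}$, and our domains become star-shaped there.

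\begin{remark}
Weinstein manifolds whose symplectic homology vanishes for prescribed primes were discovered by Abouzaid and Seidel \cite{AS2}. We use the version of Lazarev and Sylvan \cite{LS}. That the product is standard follows from the work of Cieliebak and Eliashberg \cite{CE}. Domains fibered by discs over a Liouville domain appear in \cite{Ush}. Our contribution is to combine these ingredients, so that the vanishing of symplectic homology of an exotic manifold becomes a quantitative property of a domain in $\R^{2n}$.
\end{remark}

\begin{remark}
The restriction $n\geq6$ comes only from \cite{LS}. We do not settle \textbf{(B)} for $n=3,4,5$, or \textbf{(A)} for $2\leq n\leq5$. Nor do we decide whether displacement energy is bounded by a multiple of $c_\Q$.
\end{remark}

\subsection{Applications to displacement energy and spectral norms}

Let $e$ be displacement energy in $\R^{2n}$ and let $c_{HZ}$ be the Hofer-Zehnder capacity. For every field and every $U\in\mathcal S_{2n}$ one has the energy-capacity inequalities
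\begin{equation}\label{ec}
c_{HZ}(\Int U)\leq c_\K(U)\leq e(U),
\end{equation}
see \cite{FGS,FS}. Their proofs use only formal properties of spectral invariants, which hold over any field. Neither inequality can be reversed up to a constant when $\K=\F_p$.

\begin{cor}\label{energy}
Let $n\geq6$ and let $p$ be a prime. The ratios $e(U)/c_p(U)$ and $c_p(U)/c_{HZ}(\Int U)$ are both unbounded on $\mathcal S_{2n}$.
\end{cor}

Let $\gamma_p$ be the spectral norm over $\F_p$ on the group $\Ham_c(\R^{2n})$ of compactly supported Hamiltonian diffeomorphisms \cite{Vit92,FS}. It is bounded above by Hofer's norm $\|\cdot\|$.

\begin{cor}\label{norms}
Let $n\geq6$ and let $p\neq q$ be primes. There is a sequence $\phi_l\in\Ham_c(\R^{2n})$, supported in a fixed ball, such that
\[ \gamma_p(\phi_l)\to0\qquad\text{and}\qquad\|\phi_l\|\geq\gamma_q(\phi_l)\geq\tfrac12 . \]
\end{cor}

\section{Symplectic homology and the bar of the unit}\label{sec-SH}

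The three lemmas of this section are variants of known results. We prove them because we need them over an arbitrary field and in a non-compact product. Throughout the section, $\K$ is fixed and all Liouville domains are contractible.

\subsection{Background on symplectic homology}

We refer to \cite{Vit99,Sei,FS} for the constructions recalled here. Let $(V,\lambda)$ be a Liouville domain with completion $\widehat V$ and Liouville flow $Z^t$. For $A\subset\widehat V$ and $C>0$ put $CA=Z^{\ln C}(A)$. The radial coordinate $r:\widehat V\to[0,\infty)$ satisfies $r\circ Z^t=e^tr$ and $V=\{r\leq1\}$. By a \emph{period} we mean a period of a closed Reeb orbit on $\partial V$. The periods form a closed, nowhere dense subset of $(0,\infty)$.

We use the sign conventions of \cite{SZ}:
\[ i_{X_H}d\lambda=-dH,\qquad \mathcal A_H(x)=\int_0^1H_t(x(t))\,dt-\int x^*\lambda . \]
An orbit of $H=h(r)$ at level $r$ has action $h(r)-rh'(r)$.

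A Hamiltonian is \emph{admissible of slope $\beta>0$} if $\beta$ is not a period and the Hamiltonian equals $-\beta r+{\rm const}$ outside a compact set. A non-degenerate admissible $H$ has a Floer complex $\CF(H)$, with subcomplexes $\CF^{(-\infty,a)}(H)$ and quotients $\CF^{[a,\infty)}(H)$. If $H\geq H'$, there is a continuation map $\CF(H)\to\CF(H')$ which does not increase action.

The total homology $\HF(H)$ depends only on the slope and is denoted by $\SH^\beta(V;\K)$. The direct limit over $\beta$ is $\SH(V;\K)$. If $\beta$ is below all periods, then $\SH^\beta(V;\K)\cong H_*(V,\partial V;\K)$. This space is one-dimensional and lies in the degree of a local maximum of a small Morse Hamiltonian. The images of its generator are denoted by $1_\beta\in\SH^\beta(V;\K)$, and they represent the unit of $\SH(V;\K)$.

Definition \ref{def-cap} thus makes sense for $V$, with $c_\K(V)\in(0,\infty]$. Write $B(a)=\{\pi|z|^2\leq a\}\subset\C^k$. Then
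\begin{equation}\label{basic}
c_\K(CV)=Cc_\K(V),\qquad c_\K(B(a))=a,\qquad c_\K(V)<\infty\iff\SH(V;\K)=0.
\end{equation}

The \emph{spectral invariant} of a Hamiltonian $H$ of slope $\beta$ is
\[ \rho(H)=\inf\{a\mid 1_\beta\text{ maps to zero in }\HF^{[a,\infty)}(H)\}. \]
It is monotone in $H$ and satisfies $\rho(H+m)=\rho(H)+m$ for constants $m$. It therefore extends by continuity to degenerate $H$. If $1_\beta\neq0$, it is the action of an orbit of $H$.

Fix a smooth $f\geq0$ on $\widehat V$ with $f=r$ outside $V$. For compactly supported $G$, set
\[ \rho_V(G)=\lim_{\delta\to0^+}\rho(G-\delta f). \]
The limit does not change if $f$ is altered on a compact set. For $G\geq0$ we have $0\leq\rho_V(G)\leq\max G$. From now on, the letter $G$ always denotes an autonomous, compactly supported Hamiltonian.

\subsection{The capacity in terms of spectral invariants}

For versions of the next lemma, see \cite{Her04,BK,Mai}.

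\begin{lemma}\label{cap-spec}
\begin{itemize}
\item[(a)] If $\supp G\subset\Int V$, then $\rho_V(G)\leq c_\K(V)$.
\item[(b)] If $0<m<c_\K(V)$, there is a $G$ supported in $\Int V$ with $0\leq G\leq m$ and $\rho_V(G)=m$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We may assume that $c_\K(V)<\infty$. Let $\beta>c_\K(V)$ be a non-period, and let $\delta<\beta$ be below all periods. Take $m>\max\{\beta,\max G\}$, and take $0<r_1<1$ with $\supp G\subset\{r<r_1\}$. Choose a smooth non-increasing function $h$ and numbers $r_1<r_*<r_0<1$ such that:
\begin{itemize}
\item $h=m$ on $[0,r_1]$, and $h(r)=\delta(1-r)$ for $r\geq1$;
\item $h$ is concave on $[0,r_*]$ and convex on $[r_*,\infty)$;
\item $h'=-\beta$ near $r_0$.
\end{itemize}
This is possible because $m>\beta$. Put $H=h(r)$. Since $G-\delta f\leq H$, it suffices to prove $\rho(H)\leq\beta$.

Let $a=h(r_0)+\beta r_0$. The tangent line of $h$ at $r_0$ lies below $h$ at $r=1$, so $a\leq\beta$. The function $h-rh'$ is at least $m$ on $[0,r_*]$ and is non-increasing on $[r_*,\infty)$. As $\beta$ is not a period, the orbits of $H$ in $\{r<r_0\}$ have action greater than $a$, and the other orbits have action less than $a$.

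Let $H'\leq H$ agree with $H$ on $\{r\leq r_0\}$ and continue with slope $\beta$. Perturb both Hamiltonians slightly to make them non-degenerate, in the same way on $\{r\leq r_0\}$. The complexes $\CF^{[a,\infty)}(H)$ and $\CF^{[a,\infty)}(H')=\CF(H')$ then have the same generators. Use a monotone homotopy which is constant on $\{r\leq r_0\}$. Stationary cylinders contribute the identity to the continuation map, and all other solutions strictly lower the action. Hence
\[ \HF^{[a,\infty)}(H)\to\HF(H') \]
is an isomorphism. It sends the image of $1_\delta$ to $1_\beta=0$. Therefore $\rho(H)\leq a\leq\beta$.

(b) Choose a non-period $\beta$ with $m<\beta<c_\K(V)$, and $r_1>0$ with $m<\beta(1-r_1)$. Let $h$ be concave, zero near $0$, and such that $h'=-\beta$ on $[r_1,\infty)$. All orbits of $H=h(r)$ have non-negative action, and $1_\beta\neq0$. Thus $\rho(H)\geq0$.

The function $m+H$ is negative near $\partial V$ and outside $V$. We can therefore choose $G$ supported in $\Int V$ with $\max\{m+H,0\}\leq G\leq m$. For $\delta<\beta/2$, the inequality $G-\delta f\geq m+H$ holds outside a compact set independent of $\delta$. So $G-\delta f\geq m+H-O(\delta)$ everywhere. It follows that $\rho_V(G)\geq m$. The opposite inequality holds because $G\leq m$.
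\end{proof}

\subsection{Products and subdomains}

Let $M=\widehat V_1\times\widehat V_2$, with radial coordinates $r_1,r_2$ and functions $f_1,f_2$ as above. We allow $V_2$ to be a point. Write $(H_1\oplus H_2)(w,z)=H_1(w)+H_2(z)$.

Consider Hamiltonians on $M$ which, outside a compact set, equal $H_1\oplus H_2$ with $H_1,H_2$ admissible of slopes below all periods. Use almost complex structures which, outside a compact set, are products of structures of contact type at infinity.

Let $u$ solve the Floer equation or a continuation equation for such data. Wherever $r_1\circ u$ is large the equation splits, and the first component of $u$ solves the equation for a Hamiltonian linear in $r_1$. The usual maximum principle therefore bounds $r_1\circ u$, and likewise $r_2\circ u$; compare \cite{Oan}. Floer homology and continuation maps are thus defined for this class.

For $H_1\oplus H_2$ and a product almost complex structure, the filtered Floer complex is $\CF(H_1)\otimes\CF(H_2)$. So the total homology is one-dimensional for the whole class, and lies in the degree of a local maximum. We define $\rho$ using its generator, and put
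\[ \rho_M(G)=\lim_{\delta\to0^+}\rho\big(G-\delta(f_1\oplus f_2)\big). \]
If $V_2$ is a point, this is $\rho_{V_1}(G)$.

The next lemma is a form of the product formula of Entov and Polterovich \cite{EP}.

\begin{lemma}\label{product}
Let $G,G_1,G_2$ be compactly supported on $M,\widehat V_1,\widehat V_2$ respectively, and let $m\in\R$. If $G\leq G_1\oplus G_2+m$, then
\[ \rho_M(G)\leq\rho_{V_1}(G_1)+\rho_{V_2}(G_2)+m . \]
The same is true with both inequalities reversed.
\end{lemma}

\begin{proof}
Let $H_1,H_2$ be non-degenerate and of small slope. Over a field, the filtered complex $\CF(H_i)$ is a direct sum of two-dimensional acyclic complexes and a single generator of action $\rho(H_i)$, see \cite{UZ}. In the tensor product, the only summand which is not acyclic is the product of these two generators. Hence
\[ \rho(H_1\oplus H_2)=\rho(H_1)+\rho(H_2). \]
By continuity this also holds for $H_i=G_i-\delta f_i$. Now compare $G-\delta(f_1\oplus f_2)$ with $H_1\oplus H_2+m$ by monotonicity, and let $\delta\to0$.
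\end{proof}

We also need a locality statement. For closed aspherical manifolds, results of this kind are due to Ganor and Tanny \cite{GT}.

\begin{lemma}\label{local}
Let $U_1,\dots,U_l$ be contractible Liouville domains of dimension $\dim M$, symplectically embedded in $M$ with disjoint images. Let $G_j\geq0$ be supported in $\Int U_j$, and put $G=G_1+\dots+G_l$. Then
\[ \rho_M(G)\leq\max_j\rho_{U_j}(G_j), \]
and equality holds if $l=1$.
\end{lemma}

\begin{proof}
Put $U=\bigcup U_j$. Adding a compactly supported exact form to the primitive on $M$ does not change actions. Since each $U_j$ is contractible, we may thus assume that this primitive restricts to the Liouville form of $U_j$.

Each $\partial U_j$ is connected, so $M\setminus\Int U$ is connected. Hence there is a Morse function $f$ on $M$ with these properties:
\begin{itemize}
\item $f=f_1\oplus f_2$ outside a compact set;
\item near $\partial U_j$, the function $f$ is the radial coordinate of $U_j$;
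\item $f$ has one local minimum $x_j$ in each $U_j$, and no other local minima.
\end{itemize}
We use $f$ to compute $\rho_M$. We use $f|_{U_j}$, extended by the radial coordinate, to compute $\rho_{U_j}$.

Fix $a>0$ and let $\delta$ be small. The $1$-periodic orbits of $-\delta f$ are its critical points. The orbits of $F=G-\delta f$ outside $U$ are critical points of $f$, of action $O(\delta)$. So $\CF^{[a,\infty)}(F)$ is generated by orbits in $U$. Any perturbation needed for non-degeneracy is made in $\Int U$.

Choose the almost complex structure to be of contact type near $\partial U$. There $F=-\delta r$, so the integrated maximum principle \cite[Lemma 7.2]{AS1} applies: a Floer trajectory with both ends in $U$ stays in $U$. The same holds for continuation trajectories from $-\delta f$ to $F$, for a homotopy supported in $\Int U$. It also holds in each $\widehat U_j$. Consequently
\[ \HF^{[a,\infty)}(F)=\bigoplus_j\HF^{[a,\infty)}(G_j-\delta f), \]
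where the $j$-th summand is computed in $\widehat U_j$. Moreover, the image of $x_j$ under continuation is the same whether it is computed in $M$ or in $\widehat U_j$.

For degree reasons, the generator of $\HF(-\delta f)$ on $M$ is represented by a non-zero combination $\sum\kappa_jx_j$, while $x_j$ represents the generator on $\widehat U_j$. So the unit of $M$ vanishes in $\HF^{[a,\infty)}(F)$ if all the units of the $U_j$ vanish in their summands. When $l=1$ the converse holds too. All the spectral invariants in the statement are non-negative, so they are determined by these vanishing conditions for $a>0$.
\end{proof}

\subsection{Proof of Theorem \ref{stability}}

\begin{proof}
Let $U$ be a contractible Liouville domain symplectically embedded in $M$, with $\dim U=\dim M$. Lemmas \ref{cap-spec} and \ref{local} give
\begin{equation}\label{sup}
c_\K(U)=\sup\{\rho_M(G)\mid G\geq0,\ \supp G\subset\Int U\}.
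\end{equation}
Taking $M=\widehat V$, we see that $U\hookrightarrow V$ implies $c_\K(U)\leq c_\K(V)$. In particular, $c_\K$ is invariant under symplectomorphisms, and it is finite on $\mathcal S_{2n}$. The theorem now follows from the scaling property in \eqref{basic}.
\end{proof}

\section{Tubes over Weinstein domains}\label{sec-tubes}

We start with two facts, which are deduced from published results in the Appendix.

\begin{prop}\label{blocks}
For every finite set $P$ of primes there is a contractible Weinstein domain $W_P$ of dimension $10$ such that, for each prime $p$,
\[ \SH(W_P;\F_p)=0\iff p\in P . \]
\end{prop}

\begin{prop}\label{standard}
Let $W$ be a contractible Weinstein domain of dimension $10$, let $k\geq1$, and give $M=\widehat W\times\C^k$ the product Liouville form.
\begin{itemize}
\item[(a)] There is a symplectomorphism $\Phi:M\to\R^{10+2k}$ which preserves the Liouville forms outside a compact set.
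\item[(b)] Let $X\subset M$ be a compact domain whose boundary is outward transverse to the Liouville field, and assume that $\bigcup_{C>0}CX=M$. Then $X$ is symplectomorphic to a star-shaped domain.
\end{itemize}
\end{prop}

Fix $n$, $p_1,\dots,p_N$ and $\eta$ as in Proposition \ref{family}. Let $W_j$ be the domain given by Proposition \ref{blocks} for $P=\{p_i\mid i\neq j\}$. By \eqref{basic}, after multiplying its Liouville form by a small constant, we have
\begin{equation}\label{blockcap}
c_{p_j}(W_j)=\infty,\qquad c_{p_i}(2W_j)\leq\eta\quad\text{for }i\neq j .
\end{equation}

Join $2W_1,\dots,2W_N$ by $N-1$ Weinstein $1$-handles to obtain a contractible Weinstein domain $W$. Let $M=\widehat W\times\C^{n-5}$, with Liouville field $Z$. On $M$ put $s(w,z)=\pi|z|^2$, so that $Zs=s$.

Choose smooth functions $\chi_j:\widehat W\to[0,1]$ which equal $1$ on $W_j$, are supported in $\Int(2W_j)$, and are non-increasing along the Liouville flow. A cut-off function of the radial coordinate of $W_j$ will do. Choose also a smooth function $g$ of the radial coordinate of $W$ which vanishes on $W$, has positive derivative outside $W$, and tends to infinity.

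\begin{dfn}
For $\vec a\in[1,\infty)^N$, let
\[ \theta_{\vec a}=1-\sum_{j=1}^N\Big(1-\frac1{a_j}\Big)\chi_j . \]
The \emph{tube} with parameters $\vec a$ is
\[ X_{\vec a}=\{(w,z)\in M\mid s\,\theta_{\vec a}(w)+g(w)\leq1\}. \]
\end{dfn}

The function $\theta_{\vec a}$ equals $1/a_j$ on $W_j$, lies between $1/a_j$ and $1$ on $2W_j$, and equals $1$ outside $\bigcup_j2W_j$. It is non-decreasing along the Liouville flow.

\begin{lemma}\label{tube}
\begin{itemize}
\item[(a)] $X_{\vec a}$ is a contractible Liouville domain satisfying the hypotheses of Proposition \ref{standard}(b).
\item[(b)] If $C\geq1$ and $a_j\leq Cb_j$ for all $j$, then $C^{-1}X_{\vec a}\subset X_{\vec b}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The function $s\theta_{\vec a}+g$ is proper, and
\[ Z(s\theta_{\vec a}+g)\geq s\theta_{\vec a}+Zg . \]
On the level set $\{s\theta_{\vec a}+g=1\}$ the right-hand side is positive. Indeed, either $s>0$, or $g=1$ and then $Zg>0$. Along every backward flow line of $Z$, the function $s\theta_{\vec a}+g$ tends to zero. Thus the dilates of $X_{\vec a}$ exhaust $M$, and the flow retracts the contractible manifold $M$ onto $X_{\vec a}$.

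(b) On $2W_j$ we have $\theta_{\vec a}=(1-\chi_j)+\chi_j/a_j$. Hence $\theta_{\vec b}\leq C\theta_{\vec a}$ everywhere. Flowing backwards for time $\ln C$ divides $s$ by $C$, and does not increase $\theta_{\vec b}$ or $g$. It therefore takes a point with $s\theta_{\vec a}+g\leq1$ to a point with $s\theta_{\vec b}+g\leq1$.
\end{proof}

\section{Proofs of Proposition \ref{family} and Theorems \ref{main} and \ref{flats}}

Fix an index $i$ and work over the field $\F_{p_i}$. We first show that for all $\vec a\in[1,\infty)^N$,
\begin{equation}\label{estimate}
a_i\leq c_{p_i}(X_{\vec a})\leq a_i+\eta .
\end{equation}

\subsection{The lower bound}

Let $0<m<a_i$. By \eqref{blockcap} and Lemma \ref{cap-spec}(b), there is a $G_1$ supported in $\Int W_i$ with $0\leq G_1\leq m$ and $\rho_{W_i}(G_1)=m$. Lemma \ref{local} gives $\rho_W(G_1)=m$. Similarly, by \eqref{basic}, there is a $G_2$ supported in $\Int B(a_i)$ with $0\leq G_2\leq m$ and spectral invariant $m$.

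Define
\[ G(w,z)=\frac{G_1(w)G_2(z)}{m}. \]
It is non-negative and supported in the interior of $W_i\times B(a_i)\subset X_{\vec a}$. The inequality $(m-G_1)(m-G_2)\geq0$ says that
\[ G\geq G_1\oplus G_2-m . \]
Lemma \ref{product} yields $\rho_M(G)\geq m+m-m=m$. By \eqref{sup}, $c_{p_i}(X_{\vec a})\geq m$. Now let $m\to a_i$.

\subsection{The upper bound}

Let $G\geq0$ be supported in $\Int X_{\vec a}$. Choose an open neighbourhood $O\subset\widehat W$ of $\bigcup_{j\neq i}\supp\chi_j$ whose closure lies in $\bigcup_{j\neq i}\Int(2W_j)$. Let $G_1\geq0$ be supported in the latter union and equal to $\max G$ on $O$. If $N=1$, take $O=\emptyset$ and $G_1=0$. By Lemmas \ref{local} and \ref{cap-spec}(a), and by \eqref{blockcap},
\[ \rho_W(G_1)\leq\eta . \]

Outside $O$ we have $\theta_{\vec a}\geq1/a_i$. Hence $s<a_i$ on the compact set
\[ \supp G\setminus(O\times\C^{n-5}). \]
Choose $G_2\geq0$ supported in $\Int B(a_i)$ and equal to $\max G$ on the projection of this set to $\C^{n-5}$. Its spectral invariant is at most $a_i$, by Lemma \ref{cap-spec}(a).

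At every point of $\supp G$, at least one of $G_1,G_2$ equals $\max G$. Therefore $G\leq G_1\oplus G_2$, and Lemma \ref{product} gives $\rho_M(G)\leq\eta+a_i$. In view of \eqref{sup}, this completes the proof of \eqref{estimate}.

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Proposition \ref{family}]
For $\vec a\in(0,\infty)^N$, put $\mu(\vec a)=\min_ja_j$ and
\[ Y_{\vec a}=\mu(\vec a)\,X_{\vec a/\mu(\vec a)}\subset M . \]
Then $Y_{C\vec a}=CY_{\vec a}$ for all $C>0$.

Suppose that $a_j\leq b_j$ for all $j$. Applying Lemma \ref{tube}(b) to $\vec a/\mu(\vec a)$ and $\vec b/\mu(\vec b)$, with $C=\mu(\vec b)/\mu(\vec a)\geq1$, we obtain
\begin{equation}\label{nested}
Y_{\vec a}\subset Y_{\vec b}.
\end{equation}
Moreover, \eqref{basic} and \eqref{estimate} give
\begin{equation}\label{Ycap}
a_j\leq c_{p_j}(Y_{\vec a})\leq a_j+\eta\,\mu(\vec a)\leq(1+\eta)a_j .
\end{equation}
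By Proposition \ref{standard}(b), $Y_{\vec a}$ is symplectomorphic to a star-shaped domain $U_{\vec a}$. Property (1) follows from \eqref{nested} and homogeneity. Property (2) follows from \eqref{Ycap} and the invariance of $c_{p_j}$ under symplectomorphisms.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{flats}]
Apply Proposition \ref{family} with $\ln(1+\eta)=\varepsilon$, and define
\[ \Psi(\vec x)=U_{(e^{x_1},\dots,e^{x_N})},\qquad F(\vec x)=\big(\ln c_{p_j}(\Psi(\vec x))\big)_{j=1}^N . \]
By property (2), $F(\vec x)-\vec x\in[0,\varepsilon]^N$. Together with Theorem \ref{stability} and property (1), this gives
\[ |\vec x-\vec y|_\infty-\varepsilon\leq|F(\vec x)-F(\vec y)|_\infty\leq d_c(\Psi(\vec x),\Psi(\vec y))\leq|\vec x-\vec y|_\infty . \]
Theorem \ref{flats} follows, and we also see that $F$ is continuous.

Now let $\vec y=(\ln a_1,\dots,\ln a_N)$. The map $\vec x\mapsto\vec y-(F(\vec x)-\vec x)$ takes the cube $\vec y-[0,\varepsilon]^N$ into itself. By Brouwer's theorem it has a fixed point $\vec x$. Then $F(\vec x)=\vec y$, so $U=\Psi(\vec x)$ is the domain required in Theorem \ref{main}.
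\end{proof}

\section{Displacement energy and spectral norms}

\begin{proof}[Proof of Corollary \ref{energy}]
Pick a prime $q\neq p$ and let $A>1$. Theorem \ref{main} provides a domain $U$ with $c_p(U)=1$ and $c_q(U)=A$. By \eqref{ec}, $e(U)\geq A$. It also provides a domain $U'$ with $c_p(U')=A$ and $c_q(U')=1$. By \eqref{ec}, $c_{HZ}(\Int U')\leq1$. Since $A$ is arbitrary, both ratios are unbounded.
\end{proof}

Recall that if $\phi$ is the time-one map of a compactly supported autonomous Hamiltonian $G$ on $\R^{2n}$, then its spectral norm is $\rho(G)+\rho(-G)$. Both terms are non-negative \cite{Vit92,FS}. For $G\geq0$, monotonicity forces $\rho(-G)=0$, so the norm equals $\rho(G)$.

\begin{proof}[Proof of Corollary \ref{norms}]
Take $N=2$, $(p_1,p_2)=(p,q)$ and $\eta=1$ in the construction above. For $l\geq1$, let $Y_l=Y_{(1/l,1)}$. By \eqref{Ycap},
\[ c_p(Y_l)\leq2/l,\qquad c_q(Y_l)\geq1 . \]
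Lemma \ref{cap-spec}(b) gives a function $G_l\geq0$ supported in $\Int Y_l$ with $\rho_{Y_l}(G_l)=1/2$ over $\F_q$. By Lemma \ref{cap-spec}(a), $\rho_{Y_l}(G_l)\leq2/l$ over $\F_p$.

Let $\phi_l$ be the time-one map of $G_l\circ\Phi^{-1}$, with $\Phi$ as in Proposition \ref{standard}(a). Applying Lemma \ref{local} to the embedding $\Phi|_{Y_l}$, over each of the two fields, we get
\[ \gamma_q(\phi_l)=1/2,\qquad\gamma_p(\phi_l)\leq2/l . \]
By \eqref{nested}, all the supports lie in the compact set $\Phi(Y_1)$.
\end{proof}

\section{Appendix}

\subsection{Contractible domains with prescribed primes}

For a Weinstein domain $V$, denote by $\mathcal W(V)$ the pretriangulated wrapped Fukaya category. We use the following results.

\begin{itemize}
\item[(I)] (Seidel and Smith \cite{SS}; Seidel \cite[Section 5]{Sei}.) Ramanujam's affine surface is the completion of a contractible Weinstein domain $R$ of dimension $4$. It contains an essential Lagrangian torus, and consequently $\SH(R;\K)\neq0$ for every field $\K$.

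\item[(II)] (Oancea \cite{Oan}; Viterbo \cite{Vit99}, see also \cite{Rit}.) Over a field, the symplectic homology of a product of Liouville manifolds is the tensor product of those of the factors. If $V'\subset V$ is a Liouville subdomain, there is a unital ring homomorphism $\SH(V;\K)\to\SH(V';\K)$.

\item[(III)] (Lazarev and Sylvan \cite{LS}.) Let $V$ be a Weinstein domain of dimension at least $10$, and let $P$ be a finite set of primes. There is a Weinstein subdomain $V_P\subset V$, diffeomorphic to $V$, such that $\mathcal W(V_P;\Z)\simeq\mathcal W(V;\Z)[1/P]$. In particular, $\mathcal W(V_P;\F_p)$ is trivial for $p\in P$, and is equivalent to $\mathcal W(V;\F_p)$ for $p\notin P$.

\item[(IV)] For a Weinstein domain $V$, the category $\mathcal W(V;\K)$ is trivial if and only if $\SH(V;\K)=0$. One direction holds because wrapped Floer groups are unital modules over symplectic homology \cite{Rit}. The other holds because the unit lies in the image of the open-closed map \cite{CDGG,GPS}.
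\end{itemize}

\begin{proof}[Proof of Proposition \ref{blocks}]
Let $V'$ be a Weinstein domain with completion $\widehat R\times\widehat R\times T^*S^1$. It has dimension $10$ and the homotopy type of a circle. Since $\SH(T^*S^1;\K)\neq0$, (I) and (II) show that $\SH(V';\K)\neq0$ for every field.

Represent a generator of $\pi_1(V')$ by an embedded isotropic circle in $\partial V'$. Its conformal symplectic normal bundle is trivial, being a symplectic bundle over a circle. Attach a Weinstein $2$-handle along it. The resulting domain $V$ is contractible, and $\SH(V;\K)\neq0$ for every field by (II). By (III) and (IV), the domain $W_P=V_P$ has the required properties.
\end{proof}

\subsection{Stabilization gives the standard space}

We use two results from \cite{CE}.

\begin{itemize}
\item[(V)] (Chapter 14.) Let two flexible Weinstein structures be given on a compact manifold of dimension greater than four. If their symplectic forms are homotopic as non-degenerate two-forms, then the structures are Weinstein homotopic. Subcritical structures are flexible.

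\item[(VI)] (Proposition 11.8.) If two Liouville domains are Liouville homotopic, then their completions are related by an exact symplectomorphism which preserves the Liouville forms outside a compact set.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{standard}]
(a) Put $n=5+k$. The manifold $M$ is the completion of a contractible Weinstein domain $D$ of dimension $2n$, all of whose handles have index at most $5$. As $5<n$, this domain is subcritical. As $5\leq2n-3$, the map $\pi_1(\partial D)\to\pi_1(D)$ is an isomorphism. By the $h$-cobordism theorem, $D$ is diffeomorphic to a ball.

On a ball, any two non-degenerate two-forms inducing the same orientation are homotopic. By (V), $D$ is Weinstein homotopic to the standard ball, and (VI) provides $\Phi$.

(b) For large $C$, the interior of $CX$ contains the compact set from (a). The boundary of $\Phi(CX)$ is then outward transverse to the radial vector field, so $\Phi(CX)$ is star-shaped. The map
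\[ X\to CX\to\Phi(CX)\to C^{-1}\Phi(CX) \]
multiplies the symplectic form first by $C$ and then by $C^{-1}$. It is thus a symplectomorphism from $X$ onto a star-shaped domain.
\end{proof}

\end{document}
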